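\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\zb}{{\bar z}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Stable Willmore spheres are superconformal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the stable Willmore two-spheres in every codimension. A nonround
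Willmore sphere in $\Sf^n$ is stable if and only if $n=4$ and it is
superconformal. Hence every local minimum of the Willmore functional among
immersed spheres is an absolute minimum in its regular homotopy class. We also
compute the Morse index of all Willmore spheres in $\Sf^4$. For $n\geq5$ the
index of a nonround Willmore sphere is at least $n-4$, and this value is attained
only by the conformal images of complex hyperbolas in $\C^2$.
\end{abstract}

An immersed closed surface $f\colon M^2\to\Sf^n$, $n\geq3$, with mean curvature
vector $H$ is called \emph{Willmore} if it is a critical point of the functional
$$
\W(f)=\int_M(1+|H|^2)\,dA.
$$
Its \emph{index} $\ind(f)$ is the largest dimension of a space of normal vector
fields on which the second variation of $\W$ is negative definite, and $f$ is
\emph{stable} if the index is zero. A surface is \emph{superconformal} if its
ellipse of curvature is a circle at every point, where we allow the radius to
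vanish. These notions are conformally invariant, so they apply equally to
surfaces in $\R^n$.

In codimension two, superconformal surfaces are a source of stable ones. An
oriented surface in $\Sf^4$ with normal Euler number $e$ satisfies Wintgen's
inequality \cite{wi}
\begin{equation}\label{wintgen}
\W(f)\geq2\pi(\chi(M)+|e|),
\end{equation}
with equality if and only if it is superconformal and its normal curvature does
not change sign. These surfaces come from holomorphic curves in twistor space
\cite{fr}, and Dajczer and Tojeiro \cite{dt} parametrized them in terms of minimal
surfaces. They minimize $\W$ in their regular homotopy class, and among them
there are spheres of arbitrarily large energy.

In higher codimension superconformality is a much weaker condition, and it is
independent of being Willmore. Dajczer and Vlachos \cite{dv} showed that the
duality of superconformal surfaces in $\R^4$ persists exactly for those that are
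\emph{S-Willmore} in the sense of Ejiri \cite{ej}, and that the dual collapses to a
point exactly for Euclidean minimal surfaces. This leaves open what becomes of
the variational property of superconformal surfaces, and whether $\W$ has other
local minima. In this paper we answer both questions in genus zero.

The critical points in genus zero are now well understood. Bryant \cite{br}
proved that Willmore spheres in $\Sf^3$ are Euclidean minimal surfaces with planar
ends. In $\Sf^4$ one has to add the superconformal ones \cite{ej}, \cite{mo}. In
higher codimension there are Willmore spheres that are not S-Willmore \cite{dw},
\cite{mww}, and the full classification was recently obtained by Ma, Pedit and
Wang \cite{mpw}.

Much less is known about their second variation. In $\Sf^3$, Michelat \cite{mi}
bounded the index by the number of ends, and Hirsch and M\"ader-Baumdicker
\cite{hm}, in part with Kusner \cite{hkm}, showed that it equals $\W/4\pi-3$ for a
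nonround sphere. For surfaces that are minimal in $\Sf^n$ the question reduces to
the spectrum of the Jacobi operator of the area; see Weiner \cite{we} and Kusner
and Wang \cite{kw}. We know of no earlier result on the stability of arbitrary
Willmore spheres in higher codimension.

By a \emph{complex hyperbola} we mean a curve in $\C^2=\R^4\subset\R^n$ given by
$uv=1$ in some complex affine coordinates. Adding its two ends gives an immersed
superconformal sphere in $\Sf^n$ with $\W=8\pi$. The Whitney sphere is an example.

\begin{theorem}\label{main}
Let $f\colon S^2\to\Sf^n$, $n\geq3$, be a Willmore immersion that is not a round
sphere. Then $f$ is stable if and only if $n=4$ and $f$ is superconformal.
Moreover, for $n\geq5$ the following hold:
\begin{itemize}
\item[(i)] If $f$ is conformally equivalent to a complex hyperbola, then
$\ind(f)=n-4$.
\item[(ii)] In all other cases $\ind(f)\geq2(n-4)$.
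\end{itemize}
\end{theorem}

The surface is not assumed to be substantial, and variations are taken in
$\Sf^n$. Thus every nonround superconformal Willmore sphere of $\Sf^4$ becomes
unstable in $\Sf^5$. The bound in $(ii)$ is attained for every $n\geq5$; see Remark
\ref{sharp}.

\begin{corollary}\label{local}
For every $n\geq3$, a local minimum of $\W$ among immersions $S^2\to\Sf^n$ is an
absolute minimum in its regular homotopy class.
\end{corollary}

In low codimension the index can be computed exactly.

\begin{theorem}\label{main2}
Let $f\colon S^2\to\Sf^n$, $n\leq4$, be a Willmore immersion that is not
superconformal. Then
$$
\ind(f)=(n-2)\frac{\W(f)}{4\pi}-n>0.
$$
\end{theorem}

The case $n=3$ is the result of \cite{hm} and \cite{hkm} quoted above, and is
obtained here along the way. For $n=4$, the two theorems together give the index
of every Willmore sphere.

The proofs do not use the classification in \cite{mpw}. They distinguish whether
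$f$ has no dual, a nonconstant dual, or a dual that is a point. In the first two
cases we use holomorphic sections as test variations. For area and energy this
idea is due to Siu and Yau \cite{sy}, Micallef \cite{mic} and Micallef and Moore
\cite{mm}; see also \cite{bur}. The Willmore functional is the energy of a map
into a symmetric space with indefinite metric, so holomorphic sections give no
sign in general. The main new point is an orthogonality condition that removes
the indefinite terms and still leaves enough sections. In the third case such
sections are not available in general. There we use Jacobi fields of logarithmic
growth, whose relevance in codimension one was discovered in \cite{hm}, and we
produce them in any codimension by a count of quadratic differentials.

The last section deals with codimension at most two.

\section{Preliminaries}

In this section we recall the light cone formalism of \cite{bpp} and the basic
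facts on dual surfaces; see also \cite{ma} and \cite[Section 2]{mpw}.
\medskip

We regard $\Sf^n$ as the projectivized light cone of the Lorentzian space
$\mathbb{L}^{n+2}$. All bundles are complexified, and $\<\,,\,\>$ is extended
complex bilinearly. Let $f\colon S^2\to\Sf^n$ be an immersion, $z=y_1+iy_2$ a local
complex coordinate for the induced metric, and $Y$ the forward lift of $f$ with
$\<Y_z,Y_\zb\>=1/2$. The \emph{central sphere congruence} is the Lorentzian bundle
$$
V=\spa\{Y,Y_z,Y_\zb,Y_{z\zb}\}.
$$
We set $\N=V^\perp$ and denote by $D$ the connections induced on $V$ and $\N$ by
orthogonal projection. Let $N\in V$ be the real null vector with $\<N,Y\>=-1$ and
$\<N,Y_z\>=0$. There are a function $s$ and a section $\kappa$ of $\N$ such that
\begin{equation}\label{structure}
\begin{aligned}
Y_{zz}&=-\tfrac s2Y+\kappa,&
N_z&=-2|\kappa|^2Y_z-sY_\zb+2D_\zb\kappa,\\
Y_{z\zb}&=-|\kappa|^2Y+\tfrac12N,\qquad&
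\psi_z&=D_z\psi+2\<\psi,D_\zb\kappa\>Y-2\<\psi,\kappa\>Y_\zb
\end{aligned}
\end{equation}
for any section $\psi$ of $\N$. The surface is round if and only if $\kappa=0$, and
superconformal if and only if $\<\kappa,\kappa\>=0$. We have
$\W(f)=4\pi+4\int|\kappa|^2dy_1dy_2$, and $f$ is Willmore if and only if
\begin{equation}\label{willmore}
D_\zb D_\zb\kappa+\tfrac{\bar s}2\kappa=0.
\end{equation}
From now on $f$ is Willmore, hence real analytic.

A normal vector field along $f$ is the same as a section $\xi$ of $\N$ that scales
like $Y$ under changes of coordinate. We write $Q$ for the second variation of
$\W$, extended complex bilinearly. The index is also the largest dimension of a
complex space on which the Hermitian form $Q(\xi,\bar\xi)$ is negative definite.

The derivative $V_z$ of the map $V$ into the Grassmannian is the homomorphism
$\Phi\colon V\to\N$ given by $\Phi X=(X_z)^\perp$. By (\ref{structure}), it and its
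transpose satisfy
\begin{equation}\label{phi}
\begin{gathered}
\Phi Y=\Phi Y_\zb=0,\qquad\Phi Y_z=\kappa,\qquad\Phi N=2D_\zb\kappa,\\
\Phi^t\psi=2\<\psi,\kappa\>Y_\zb-2\<\psi,D_\zb\kappa\>Y.
\end{gathered}
\end{equation}
Equation (\ref{willmore}) says that $D_\zb\Phi=0$, that is, the map $V$ is harmonic.

The operator $D_\zb$ turns $V$ and $\N$ into holomorphic bundles on which
$\<\,,\,\>$ is holomorphic. In particular $\N\cong\N^*$. The null plane bundle
$$
P=\spa\{Y,Y_\zb\}
$$
is a holomorphic subbundle of $V$, and $V/P\cong P^*$. As a smooth bundle $P$ is the
sum of a trivial line bundle and $T^{0,1}S^2$, so $\deg P^*=2$. We view $\Phi\,dz$ as
a holomorphic map
$$
\Phi\colon P^*\to\N\otimes K,
$$
where $K$ is the canonical bundle, $\deg K=-2$. By the \emph{rank} of $\Phi$ we mean
its generic rank. Its kernel and image extend to holomorphic subbundles.

We use the following facts on holomorphic bundles over $S^2$, where $h^0=\dim H^0$.
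Every bundle $E$ is a sum of line bundles $\mathcal{O}(k)$ (Grothendieck), and
$h^0(E)\geq\deg E+\operatorname{rank}E$. We have $h^0(\mathcal{O}(k))=\max\{k+1,0\}$,
and $H^1(\mathcal{O}(k))=0$ for $k\geq-1$. In particular, there are no nonzero
holomorphic differentials of positive order.
\medskip

A nonround $f$ is \emph{S-Willmore} if $\Phi$ has rank one. Where $\kappa\neq0$ we can
then write $D_\zb\kappa=-\bar\mu\kappa/2$. The \emph{dual surface} is given by the null
vector $\hat Y=\frac12|\mu|^2Y+\bar\mu Y_z+\mu Y_\zb+N$ of $V$, and by \cite{ma} it
satisfies
\begin{equation}\label{dual}
\hat Y_z=\tfrac\mu2\hat Y+\rho\,(Y_z+\tfrac\mu2Y),\qquad
\rho=\bar\mu_z-2|\kappa|^2.
\end{equation}

If $\rho$ vanishes identically, the dual is a point that lies on all central
spheres. Stereographic projection from it turns $f$ into a minimal surface $x$ in
$\R^n$ with embedded planar ends \cite{br}, \cite{ej}. We then say that $f$ is
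\emph{Euclidean minimal}. Explicitly, in a coordinate $z$ for which $\infty$ is not
an end,
\begin{equation}\label{minimal}
x=\re F,\qquad F=A_0+\sum_{i=1}^m\frac{A_i}{z-p_i},\qquad\<dF,dF\>=0.
\end{equation}
Here $A_1,\dots,A_m\in\C^n$ are nonzero null vectors, $dF$ has no zeros, and
$m\geq2$ since $f$ is not round. The surface is superconformal if and only if
$\<F'',F''\>=0$. We choose $A_0$ so that $x$ misses the origin and identify $f$ with
the closed surface $I\circ x$ in $\R^n$, where $I(x)=x/|x|^2$. Then
$f^{-1}(0)=\{p_1,\dots,p_m\}$, and the normal space of $f$ at $p_i$ is
$$
U_i=\{\beta\in\R^n:\<\beta,A_i\>=0\}.
$$

Finally, any closed immersed surface $g$ in $\R^n$ satisfies the identity behind the
Li--Yau inequality \cite{ly}, \cite{ku}:
\begin{equation}\label{liyau}
\W(g)=4\pi\,\#g^{-1}(0)+\int|H_{I\circ g}|^2\,dA_{I\circ g}.
\end{equation}
In particular, $\W(f)=4\pi m$ in the situation of (\ref{minimal}).

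\section{The proofs}

For a section $\sigma$ of $\Hom(P,\N)=P^*\otimes\N$, we denote by
$$
\sigma\wedge\Phi=\sigma\Phi^t-\Phi\sigma^t
$$
the skew-symmetric endomorphism of $\N$ obtained by contraction. If
$\sigma=\alpha\otimes\psi$, it vanishes exactly where $\psi$ and $\Phi\alpha$ are
linearly dependent. On the complexified Lie algebra of the Lorentz group we use the
invariant Hermitian form $\|X\|^2=-\frac12\tr(X\bar X)$. It is indefinite, but it is
positive definite on the skew-symmetric endomorphisms of $\N$.

\begin{proposition}\label{second}
Let $\sigma$ be a holomorphic section of $\Hom(P,\N)$ whose image is orthogonal to
the image of $\Phi$. Then the normal field $\xi=\sigma(Y)$ satisfies
$$
Q(\xi,\bar\xi)=-4\int\|\sigma\wedge\Phi\|^2\,dy_1dy_2.
$$
\end{proposition}

\begin{proof}
We first express $Q$ through the map $V$. Identify $T\in\Hom(V,\N)$ with the
skew-symmetric endomorphism $T-T^t$. Then
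\begin{equation}\label{norm}
\|T\|^2=2|TY_z|^2+2|TY_\zb|^2-2\re\<TY,\overline{TN}\>.
\end{equation}
In particular $\|\Phi\|^2=2|\kappa|^2$.

Let $\dot Y$ be the lift of a real variation field that is conformal to first
order, that is,
\begin{equation}\label{conformal}
\<\dot Y_z,Y_z\>=0=\<\dot Y_\zb,Y_\zb\>.
\end{equation}
It is tangent to a family of conformal immersions $f_t$ of $S^2$. To see this, take
any family with this velocity and uniformize the induced metrics smoothly in $t$
\cite{ab}. The velocity of the correcting diffeomorphisms is a holomorphic vector
field, and we remove it by composing with its flow.

Let $V_t$ be the central sphere congruence of $f_t$, and $\Xi\in\Hom(V,\N)$ its
velocity at $t=0$. Since $V_t$ is spanned by the lift of $f_t$ and its derivatives
$\partial_z$, $\partial_\zb$, $\partial_z\partial_\zb$, we have
\begin{equation}\label{xi}
\Xi Y=\dot Y^\perp,\quad\Xi Y_z=(\dot Y_z)^\perp,\quad
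\Xi Y_\zb=(\dot Y_\zb)^\perp,\quad\Xi Y_{z\zb}=(\dot Y_{z\zb})^\perp.
\end{equation}
Moreover, $\W(f_t)=4\pi+2\int\|\Phi_t\|^2dy_1dy_2$ is, up to constants, the energy of
$V_t$. The curvature of the Grassmannian is $R(X,X')X''=-[[X,X'],X'']$, so the
linearization of the tension field $D_z\bar\Phi$ is the real operator
$$
\Xi\mapsto D_zD_\zb\Xi-[[\Xi,\Phi],\bar\Phi].
$$
As $V$ is harmonic, the second derivative of $\W(f_t)$ is $-4$ times the integral
of this expression paired with $\Xi$. Both (\ref{conformal}) and (\ref{xi}) are linear
in $\dot Y$, so we may pass to complex fields. Integrating by parts, we obtain for
every complex $\dot Y$ that satisfies (\ref{conformal}) and has normal part $\xi$,
\begin{equation}\label{hessian}
Q(\xi,\bar\xi)=4\int\big(\|D_\zb\Xi\|^2-\|[\Xi,\Phi]\|^2\big)\,dy_1dy_2.
\end{equation}

Now let $\xi=\sigma(Y)$. By assumption $\<\xi,\kappa\>=\<\xi,D_\zb\kappa\>=0$. Since
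$H^1(K^{-1})=0$, there is a global vector field $a\,\partial_z$ with
$a_\zb=2\<\xi,\bar\kappa\>$. It follows from (\ref{structure}) that
$$
\dot Y=\xi+aY_z
$$
satisfies (\ref{conformal}). By (\ref{xi}) and the holomorphicity of $\sigma$,
$$
\Xi Y=\sigma Y\quad\text{and}\quad\Xi Y_\zb=D_\zb\xi=\sigma Y_\zb.
$$
Thus $\Xi|_P=\sigma$, and therefore $D_\zb\Xi$ vanishes on $P$. Next, (\ref{structure})
gives
$$
(\dot Y_z)^V=a_zY_z-\tfrac{as}2Y,
$$
which lies in the kernel of $\bar\Phi$. Hence, by (\ref{xi}),
$$
(D_\zb\Xi)Y_z=D_\zb(\dot Y_z)^\perp-(\dot Y_{z\zb})^\perp=-\bar\Phi\,(\dot Y_z)^V=0.
$$
So $D_\zb\Xi$ vanishes on $Y,Y_z,Y_\zb$, and $\|D_\zb\Xi\|^2=0$ by (\ref{norm}).

The bracket $[\Xi,\Phi]$ preserves $V$ and $\N$. On $\N$ it equals
$\Phi\Xi^t-\Xi\Phi^t=-\sigma\wedge\Phi$, because $\Phi^t$ takes values in $P$. On $V$ it
equals $\Phi^t\Xi-\Xi^t\Phi$. This skew-symmetric map vanishes on $P$, since
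$\Phi^t\sigma=0$ and $\Phi|_P=0$. It is therefore a multiple of $Y\wedge Y_\zb$, and
$$
\|Y\wedge Y_\zb\|^2=\<Y,Y\>\<Y_\zb,Y_z\>-\<Y,Y_z\>\<Y_\zb,Y\>=0.
$$
Thus $\|[\Xi,\Phi]\|^2=\|\sigma\wedge\Phi\|^2$, and the result follows from
(\ref{hessian}).
\end{proof}

Consequently, if $\mathcal{M}$ is a complex vector space of sections as in
Proposition \ref{second}, then
\begin{equation}\label{count}
\ind(f)\geq\dim\mathcal{M}-\dim\{\sigma\in\mathcal{M}:\sigma\wedge\Phi=0\}.
\end{equation}
We apply this first to the surfaces without a dual.

\begin{proposition}\label{nodual}
If $\Phi$ has rank two, then $n\geq5$ and $\ind(f)\geq\max\{5,2n-7\}$.
\end{proposition}

\begin{proof}
Consider the symmetric holomorphic map $\Phi^t\Phi\colon P^*\to P\otimes K^2$. Its
determinant is a section of a line bundle of degree $-12$, hence zero. We claim
that there is a line subbundle $\nu\subset P^*$ with
$$
\Phi^t\Phi|_\nu=0\quad\text{and}\quad a:=\deg\nu\geq1.
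$$
If $\Phi^t\Phi=0$, take a summand of $P^*$ of largest degree. Otherwise let $\nu$ be
the kernel. Then $\Phi^t\Phi$ induces a nonzero map $(P^*/\nu)^2\to K^2$, so
$2(2-a)\leq-4$ and $a\geq4$. This proves the claim.

Let $E\subset\N_1\subset\N$ be the subbundles of ranks one and two determined by
$\Phi(\nu)$ and $\Phi(P^*)$, and set $k=\deg E$. The choice of $\nu$ means that
$E\subset\N_1^\perp$. Since $\N_1^\perp$ has rank $n-4$, we get $n\geq5$. The nonzero maps
$\nu\to E\otimes K$ and $P^*/\nu\to(\N_1/E)\otimes K$ give
$$
k\geq a+2\quad\text{and}\quad\deg\N_1\geq k+4-a.
$$
Also $\deg\N_1^\perp=\deg\N_1$, because $\N_1^\perp\cong(\N/\N_1)^*$.

Take first $\mathcal{M}=H^0(P^*\otimes E)$, which has dimension at least $2k+4$. As
$\Phi$ is generically injective, the sections with $\sigma\wedge\Phi=0$ are those of
$\nu\otimes E$. They form a space of dimension $a+k+1$. By (\ref{count}),
$$
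\ind(f)\geq k-a+3\geq5.
$$

Take next $\mathcal{M}=H^0(\nu\otimes\N_1^\perp)$, which has dimension at least
$(n-4)(a+1)+\deg\N_1$. The sections with $\sigma\wedge\Phi=0$ are again those of
$\nu\otimes E$. Hence
$$
\ind(f)\geq(n-4)(a+1)+(k+4-a)-(a+k+1)=(n-6)a+n-1,
$$
which is at least $2n-7$ if $n\geq6$.
\end{proof}

\begin{proposition}\label{withdual}
If $f$ is S-Willmore and not Euclidean minimal, then $f$ is superconformal,
$n\geq4$ and $\ind(f)\geq2(n-4)$.
\end{proposition}

\begin{proof}
Let $\ell\subset P$ and $E\subset\N$ be the line subbundles determined by the images
of $\Phi^t$ and $\Phi$, and set $l=\deg\ell$, $k=\deg E$. The annihilator
$\nu\subset P^*$ of $\ell$ is the kernel of $\Phi$. It has degree $l+2$, and
$P^*/\nu=\ell^*$. The nonzero map $\ell^*\to E\otimes K$ gives $k+l\geq2$.

We show that $l\leq-2$. For a local section $e$ of $\ell$ we have $\<e,e\>=0=\<e,D_ze\>$.
Hence
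$$
q(e)=\<D_ze,D_ze\>\,dz^2
$$
defines a section $q$ of $\ell^{-2}\otimes K^2$. Since the trivial connection is flat,
we have $[D_\zb,D_z]=\bar\Phi^t\Phi-\Phi^t\bar\Phi$ on $V$. If $e$ is holomorphic, it follows
that $D_\zb D_ze=-\Phi^t\bar\Phi e\in\ell$, and so $\partial_\zb\<D_ze,D_ze\>=0$. Thus $q$ is
holomorphic. Where $\kappa\neq0$, the line $\ell$ is spanned by $e=Y_\zb+\frac{\bar\mu}2Y$,
and
$$
D_ze=\tfrac12(\rho Y+\bar\mu Y_z+N),\qquad q(e)=-\tfrac12\rho\,dz^2.
$$
By assumption $\rho$ does not vanish identically. Therefore $-2l-4\geq0$, as claimed.

It follows that $k\geq4$. A holomorphic quadratic form on a line bundle of positive
degree vanishes, so $E$ is isotropic. This means that $f$ is superconformal and
forces $n\geq4$.

The bundle $\mathcal{F}=E^\perp/E$ has rank $n-4$ and is isomorphic to its dual. We take
$\mathcal{M}=H^0(P^*\otimes E^\perp)$. The bundle $P^*\otimes E$ is an extension of line
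bundles of the positive degrees $k+l+2$ and $k-l$, so $H^1(P^*\otimes E)=0$. Hence
$\mathcal{M}$ maps onto $H^0(P^*\otimes\mathcal{F})$. Moreover, $\sigma\wedge\Phi=0$ if and
only if $\sigma(\ell)\subset E$, that is, if and only if the image of $\sigma$ lies in
$H^0(\nu\otimes\mathcal{F})$. Writing $\mathcal{F}=\bigoplus_j\mathcal{O}(d_j)$, we obtain
from (\ref{count}) that
$$
\ind(f)\geq\sum_j\big(h^0(P^*\otimes\mathcal{O}(d_j))-h^0(\nu\otimes\mathcal{O}(d_j))\big).
$$
Every term is nonnegative. Since $\deg\nu\leq0$, a term with $d_j\geq0$ is at least
$(2d_j+4)-(d_j+1)=d_j+3$. The family of integers $d_j$ is symmetric about zero.
So each zero contributes at least $3$, and each pair of opposite nonzero integers
contributes at least $4$. The sum is thus at least $2(n-4)$.
\end{proof}

In the rest of this section $f=I\circ x$ is Euclidean minimal with $m\geq2$ ends,
and $x$ is given by (\ref{minimal}). We begin with an upper bound. In codimension
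one it is contained in \cite{hm} and \cite{hkm}.

\begin{lemma}\label{upper}
The form $Q$ is nonnegative on the normal fields that vanish at $p_1,\dots,p_m$,
and $\ind(f)\leq(n-2)m-n$.
\end{lemma}

\begin{proof}
Let $\mathcal{X}$ be the space of these fields, which has codimension $(n-2)m$. If
$\xi\in\mathcal{X}$, then for small $t$ the surface $f+t\xi$ passes through the origin
exactly at the points $p_i$. By (\ref{liyau}) and Fatou's lemma,
\begin{equation}\label{fatou}
Q(\xi,\xi)\geq2\int|\dot H|^2\,dA_x,
\end{equation}
where $\dot H$ is the derivative at $t=0$ of the mean curvature vector of
$I\circ(f+t\xi)$.

The normal parts along $f$ of the constant vectors $c\in\R^n$ lie in the kernel of
$Q$. Suppose that one of them, with $c\neq0$, belongs to $\mathcal{X}$. The corresponding
variation of $x$ is the normal part of the conformal vector field $|x|^2c-2\<x,c\>x$.
For it, $\dot H$ is twice the component of $c$ normal to $x$. By (\ref{fatou}), the
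vector $c$ is everywhere tangent to $x$. A minimal surface with a constant tangent
direction is a plane, and this contradicts $m\geq2$. Hence $Q$ is nonnegative on a
subspace of codimension $(n-2)m-n$.
\end{proof}

Let $\mathcal{Q}$ be the space of meromorphic quadratic differentials that have poles
only at the points $p_i$, of order at most four and with no term in $(z-p_i)^{-3}$.
For $m\geq2$ these $m$ vanishing conditions are independent, so
$$
\dim_\C\mathcal{Q}=(4m-3)-m=3m-3.
$$
Consider the rational functions
$$
G=\sum_{i=1}^m\Big(\frac{a_i}{z-p_i}+\frac{b_iA_i}{(z-p_i)^2}\Big),\qquad
a_i\in\C^n,\quad b_i\in\C,
$$
and set $\Lambda(G)=\<dG,dF\>$. Consider also the real vector space
$$
\mathcal{B}=\Big\{\beta\in U_1\oplus\dots\oplus U_m:\sum_i\beta_i=0\Big\},\qquad
\dim\mathcal{B}\geq(n-2)m-n,
$$
and for $\beta\in\mathcal{B}$ the $1$-form $\omega_\beta=\sum_i\beta_i\,dz/(z-p_i)$. In the
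coordinate $w=z-p_i$ we have
\begin{equation}\label{end}
F'=-A_iw^{-2}+C_i+O(w),\qquad\<A_i,A_i\>=\<A_i,C_i\>=0,
\end{equation}
because $F'$ is null. It follows that $\Lambda(G)$ and $\<\omega_\beta,dF\>$ belong to
$\mathcal{Q}$. We define
$$
\mathcal{B}_0=\{\beta\in\mathcal{B}:\<\omega_\beta,dF\>\in\operatorname{Im}\Lambda\}.
$$

\begin{lemma}\label{log}
It holds that $\ind(f)\geq\dim\mathcal{B}_0$.
\end{lemma}

\begin{proof}
For $\beta\in\mathcal{B}_0$ choose $G$, depending linearly on $\beta$, such that
$\<dG+\omega_\beta,dF\>=0$. The coefficient of $(z-p_i)^{-4}$ gives $\<a_i,A_i\>=0$. The map
$$
v=\re G+\sum_i\beta_i\log|z-p_i|
$$
is harmonic on $S^2\setminus\{p_1,\dots,p_m\}$ and satisfies $\<v_z,x_z\>=0$. Thus $x+tv$
is minimal to first order in $t$. Let $\xi_\beta$ be the normal part of the field
$dI_x(v)$ along $f$, and let $J$ be the Jacobi operator of $\W$ at $f$, so that
$Q(\xi,\zeta)=\int\<J\xi,\zeta\>dA$. For compactly supported variations of $x$, the second
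variation of $\W$ is $2\int|\dot H|^2dA_x$. By conformal invariance, $J\xi_\beta=0$ away from
the points $p_i$.

We describe $\xi_\beta$ near $p_i$, with $w=z-p_i$. If $A\neq0$ is null and $S$ is
smooth, then
\begin{equation}\label{inversion}
I\big(\re(A/w)+S\big)=\frac{\re(A\bar w)+|w|^2S}
{\frac12|A|^2+2\<\re(A\bar w),S\>+|w|^2|S|^2}
\end{equation}
is smooth and vanishes at $w=0$. Since $\<a_i,A_i\>=0$, there is a curve $A(t)$ of null
vectors through $A_i$ with velocity $a_i$. Then $v-\beta_i\log|w|$ is the velocity of a
family of maps $\re(A(t)/(w-tb_i))+S_t$ with $S_t$ smooth. By (\ref{inversion}), the
inverted family is smooth and takes the value $0$ at $w=tb_i$. So its velocity is a
smooth field that is tangent to $f$ at $p_i$. The remaining term is
$$
dI_x(\beta_i\log|w|)=\frac{\log|w|}{|x|^2}\big(\beta_i-2\<\beta_i,x\>f\big).
$$
Here $\<\beta_i,x\>$ is smooth because $\beta_i\in U_i$, and $|w|^2|x|^2$ is smooth and
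positive. Altogether,
$$
\xi_\beta=\xi_0+\big(|w|^2\log|w|\big)\,\xi_1,\qquad
\xi_0(p_i)=0,\quad\xi_1(p_i)=\frac{2\beta_i}{|A_i|^2},
$$
with smooth normal fields $\xi_0$ and $\xi_1$.

In particular, $\xi_\beta$ lies in the Sobolev space $W^{2,2}\subset C^0$, to which $Q$
extends continuously. The operator $J$ has smooth coefficients and principal part
$\frac12\Delta^2$. The function $|w|^2\log|w|$ is $8\pi$ times the fundamental solution
of the flat bi-Laplacian, and its derivatives of order at most three are integrable.
Hence the distribution $J\xi_\beta$ is a sum of point masses at the $p_i$ and an
integrable section. The latter vanishes, since $J\xi_\beta=0$ away from the $p_i$.
Thus there are constants $c_i>0$, independent of $\beta$, such that
$$
Q(\xi_\beta,\zeta)=\sum_ic_i\<\beta_i,\zeta(p_i)\>\quad\text{for all }\zeta\in W^{2,2}.
$$
In particular, $Q(\xi_\beta,\xi_\beta)=0$.

Choose smooth normal fields $\zeta_\beta$, linear in $\beta$, with $\zeta_\beta(p_i)=\beta_i$.
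Then
$$
Q(\xi_\beta-\varepsilon\zeta_\beta,\xi_\beta-\varepsilon\zeta_\beta)
=-2\varepsilon\sum_ic_i|\beta_i|^2+\varepsilon^2Q(\zeta_\beta,\zeta_\beta)
$$
is negative definite on $\mathcal{B}_0$ for small $\varepsilon>0$. Approximation by smooth
fields concludes the proof.
\end{proof}

\begin{proposition}\label{ends}
If $f$ is Euclidean minimal with $m\geq2$ ends, then
$$
(n-4)(m-1)\leq\ind(f)\leq(n-2)m-n.
$$
\end{proposition}

\begin{proof}
The upper bound is Lemma \ref{upper}. Let $\mathcal{L}$ be the line bundle whose
sections are the $1$-forms with at most double poles at the $p_i$. Then $dF$ is a
nowhere vanishing section of $\mathcal{L}\otimes\C^n$. So we can choose $u_1,u_2\in\C^n$
such that $\omega_j=\<u_j,dF\>$, $j=1,2$, are nonzero sections of $\mathcal{L}$ without
common zeros.

Let $\mathcal{S}\subset H^0(\mathcal{L})$ be the $m$-dimensional space spanned by the
forms $dz/(z-p_i)^2$. Taking $b_i=0$ and $a_i\in\spa\{u_1,u_2\}$, we see that
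$\operatorname{Im}\Lambda$ contains $\varphi_1\omega_1+\varphi_2\omega_2$ for all
$\varphi_1,\varphi_2\in\mathcal{S}$. If this expression vanishes, then
$\varphi_1/\omega_2=-\varphi_2/\omega_1$ has no poles, so it is constant. Therefore
$\dim_\C\operatorname{Im}\Lambda\geq2m-1$, and the image has complex codimension at most
$m-2$ in $\mathcal{Q}$. We conclude that
$$
\dim\mathcal{B}_0\geq(n-2)m-n-2(m-2)=(n-4)(m-1),
$$
and Lemma \ref{log} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n\geq5$]
If $f$ is not Euclidean minimal, then $\ind(f)\geq2(n-4)$ by Propositions
\ref{nodual} and \ref{withdual}. The same bound holds, by Proposition \ref{ends}, if $f$
is Euclidean minimal with $m\geq3$.

If $m=2$, then $\<dF,dF\>=0$ gives $\<A_1,A_2\>=0$. The vectors $A_1,A_2$ are independent,
since $dF$ has no zeros, so they span an isotropic plane. Taking real parts maps this
plane homothetically onto a real $4$-space, which thus becomes $\C^2$. The curve
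$((z-p_1)^{-1},(z-p_2)^{-1})$ is a hyperbola in it, and every complex hyperbola arises
in this way. For $m=2$, both bounds in Proposition \ref{ends} equal $n-4$. In
particular, $f$ is unstable in all cases.
\end{proof}

\begin{remark}\label{sharp}
The lower bound in Proposition \ref{ends} is attained for all $m\geq2$ and $n\geq4$.
Take $A_1,\dots,A_m$ generic in an isotropic plane, so that $x$ is a complex curve in
$\C^2\subset\R^n$. By reflection symmetry, $Q$ is the direct sum of the second variation
in $\R^4$ and $n-4$ copies of a form on functions. The first summand is nonnegative by
(\ref{wintgen}). The form on functions has the constants in its kernel and is
nonnegative on the functions that vanish at all $p_i$, so its index is at most $m-1$.
Hence $\ind(f)=(n-4)(m-1)$. The case $m=3$ shows that part $(ii)$ of Theorem \ref{main}
is sharp. We do not know whether $\ind(f)\geq(n-4)(\W(f)/4\pi-1)$ holds for all Willmore
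spheres.
\end{remark}

\section{The codimension two case}

In this section $n\leq4$. We prove Theorem \ref{main2} and complete the proof of
Theorem \ref{main}. By Propositions \ref{nodual} and \ref{withdual}, a Willmore sphere
that is not superconformal is Euclidean minimal, as is known from \cite{br}, \cite{ej}
and \cite{mo}. For such a surface the count in Proposition \ref{ends} can be improved.
The quartic differential used below is a linearized version of Bryant's \cite{br}.

\begin{lemma}\label{onto}
If $n\leq4$ and $\Omega=\<F'',F''\>\,dz^4$ does not vanish identically, then $\Lambda$ maps
onto $\mathcal{Q}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a linear form on $\mathcal{Q}$ that vanishes on the image of $\Lambda$. A
quadratic differential on $S^2$ is determined by its principal parts. Hence there are
germs of holomorphic vector fields $\theta_i\partial_z$ at $p_i$ such that
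$$
\lambda(q\,dz^2)=\sum_i\res_{p_i}(\theta_iq\,dz).
$$
Let $B$ be the sum of the principal parts of the germs $\theta_iF'$. Then
$B_i=B-\theta_iF'$ is holomorphic at $p_i$. The residue theorem for $\<B,dG\>$ gives
$$
0=\lambda(\Lambda(G))=-\sum_i\res_{p_i}\<B_i,dG\>=\sum_i\res_{p_i}\<dB_i,G\>
$$
for all $G$. Therefore,
\begin{equation}\label{bi}
B_i'(p_i)=0\quad\text{and}\quad\<B_i''(p_i),A_i\>=0.
\end{equation}
Near $p_i$ we have $\<dB,dF\>=\<dB_i,dF\>$, which has no pole by (\ref{end}) and (\ref{bi}).
So $\<dB,dF\>$ is a holomorphic quadratic differential, and thus zero.

We claim that $F'\wedge F''\wedge B'=0$. All three vectors are orthogonal to $F'$, so
this is clear for $n=3$. For $n=4$, the same fact shows that their cross product is
$\varphi F'$, where $\varphi\,dz^3$ is a meromorphic cubic differential. It has no poles
away from the ends, since $dF$ has no zeros. At $p_i$ we may replace $B$ by $B_i$. There
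$F'\wedge F''=O(w^{-3})$ and $B_i'=O(w)$, while $F'$ has a double pole. Hence $\varphi\,dz^3$
is holomorphic, and the claim follows.

Since $\Omega\neq0$, the vectors $F'$ and $F''$ are generically independent. By the claim,
there are a meromorphic vector field $\tau\partial_z$ and a meromorphic function $h$ with
\begin{equation}\label{split}
dB=d(\tau F')+h\,dF.
\end{equation}

We show that $h\Omega$ has no poles. Fix $p\in S^2$ and a coordinate $w$ centered at $p$,
with $w=z-p_i$ if $p=p_i$. In this paragraph primes denote derivatives in $w$. Set
$\epsilon=1$ and $\tilde B=B_i$ if $p=p_i$, and otherwise set $\epsilon=0$ and $\tilde B=B$.
Write
$$
F'=w^{-2\epsilon}g\,\Gamma,
$$
where $g$ and $\Gamma$ are holomorphic, $g(0)\neq0$, and one component of $\Gamma$ is
identically $1$. By (\ref{end}), the order of vanishing $r$ of $\Gamma'$ satisfies
$r\geq\epsilon$. Moreover,
$$
\Omega=w^{-4\epsilon}g^2\<\Gamma',\Gamma'\>\,dw^4=O(w^{2r-4\epsilon})\,dw^4.
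$$
By (\ref{bi}) and (\ref{split}), there is a meromorphic function $\eta$ such that
$$
\tilde B'=\eta\,\Gamma'+(\eta'+w^{-2\epsilon}gh)\,\Gamma=O(w^\epsilon).
$$
The distinguished component gives $\eta'+w^{-2\epsilon}gh=O(w^\epsilon)$, and then
$\eta=O(w^{\epsilon-r})$. Consequently,
$$
h\Omega=\big(O(w^\epsilon)-\eta'\big)\,O(w^{2r-2\epsilon})\,dw^4.
$$
If $r=\epsilon$, then $\eta$ is holomorphic. If $r>\epsilon$, then $\eta'=O(w^{\epsilon-r-1})$ and
the coefficient of $h\Omega$ is $O(w^{r-\epsilon-1})$. In both cases there is no pole at $p$.
Hence $h\Omega=0$, and so $h=0$.

Now $B-\tau F'$ is constant. Thus $\tau\partial_z$ is holomorphic away from the ends. At $p_i$,
the function $(\tau-\theta_i)F'$ differs from $B_i$ by a constant, so it is holomorphic with
vanishing derivative. By (\ref{end}), this means that $\tau-\theta_i=c_iw^2+O(w^4)$ for some
$c_i\in\C$. The elements of $\mathcal{Q}$ have no term in $w^{-3}$, and therefore
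$$
\lambda(q\,dz^2)=\sum_i\res_{p_i}(\tau q\,dz)=0
$$
by the residue theorem. Hence $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We know that $f$ is Euclidean minimal, with $\W(f)=4\pi m$. By Lemma \ref{onto} we have
$\mathcal{B}_0=\mathcal{B}$. Lemmas \ref{upper} and \ref{log} then give
$\ind(f)=(n-2)m-n$.

To see that this number is positive, it suffices to show that $m\geq4$. Set
$c_{ij}=\<A_i,A_j\>/(p_i-p_j)^2$ for $i\neq j$. The condition $\<A_i,C_i\>=0$ in (\ref{end})
reads $\sum_{j\neq i}c_{ij}=0$. For $m\leq3$ these equations force all $c_{ij}$ to vanish.
Then $\<F'',F''\>=0$ and $f$ is superconformal, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n\leq4$]
If $f$ is not superconformal, it is unstable by Theorem \ref{main2}. A superconformal
surface in $\Sf^3$ is round. So let $f$ be superconformal in $\Sf^4$. At each point $\kappa$
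lies in one of the two isotropic lines of $\N$, and by analyticity it lies in the same one
everywhere. Hence the normal curvature does not change sign, and equality holds in
(\ref{wintgen}). The normal Euler number is invariant under regular homotopy. Thus $f$
minimizes $\W$ in its regular homotopy class, and in particular it is stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
A local minimum is a stable Willmore sphere. By Theorem \ref{main}, it is either round,
and then has the least possible energy $4\pi$, or superconformal in $\Sf^4$. We have just
seen that the latter minimize $\W$ in their regular homotopy class.
\end{proof}

\end{document}
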